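# Universality for multi-matrix models at arbitrary coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove fixed-energy bulk universality for real symmetric, Hermitian and unitary multi-matrix models with arbitrary polynomial interaction. No smallness, convexity or uniqueness of the large-$N$ limit is assumed. For uniformly convex potentials we also prove Tracy–Widom fluctuations at the edges. Outside integrable cases, these statements were known only at small coupling. They follow from a structure theorem: up to a negligible error in total variation, such a model contains an independent GOE or GUE summand whose variance does not depend on $N$.

## 1. Introduction

### 1.1 The models

Fix $d\ge1$ and $\beta\in\{1,2\}$. Let $\mathcal H$ be the space of $N\times N$ real symmetric ($\beta=1$) or Hermitian ($\beta=2$) matrices. For $X,Y\in\mathcal H^d$ put
$$\langle X,Y\rangle=\sum_j\operatorname{Tr}X_jY_j,\qquad |X|^2=\langle X,X\rangle,\qquad \|X\|=\max_j\|X_j\|_{\rm op}.$$
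Write $\operatorname{tr}=N^{-1}\operatorname{Tr}$ and $\varepsilon=2/(\beta N)$. The Gaussian vector $W$ with density proportional to $e^{-|W|^2/2\varepsilon}$ consists of $d$ independent standard GOE or GUE matrices. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(N^{-D})$ for every $D$.

A *potential* is a function
$$\Phi(X)=N\operatorname{Re}Q(\operatorname{tr}w_1,\dots,\operatorname{tr}w_n).$$
Here $Q$ is a fixed polynomial, and the $w_i$ are fixed words in $X_1,\dots,X_d$ and in finitely many deterministic *external matrices*. These need only have norms bounded uniformly in $N$. The basic example is $\Phi=\operatorname{Tr}V(X_1,\dots,X_d)$ for a self-adjoint noncommutative polynomial $V$. We consider three kinds of model, each with an energy set $J$.

* **(C) Cutoff.** $X$ has density proportional to $e^{-\Phi/\varepsilon}\mathbf 1_{\|X\|<R}$, for any fixed $R>0$. Here $J=(-R,R)$.
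* **(F) Full space.** $X$ has density proportional to $e^{-\Phi/\varepsilon}$ and is *confined*: $\|X\|\le R_0$ w.o.p. for some constant $R_0$. Here $J=\mathbb R$. Proposition 3.2 proves confinement under a growth condition.
* **(U) Unitary.** Here $\beta=2$, the $X_j$ are unitary with density proportional to $e^{-N\Phi}$ with respect to Haar measure, and words may contain inverses. Eigenvalues mean eigenangles, $J=\mathbb R/2\pi\mathbb Z$, and differences are taken in $(-\pi,\pi]$.

Let $\lambda^j_1\ge\dots\ge\lambda^j_N$ be the eigenvalues of $X_j$, and $\mu_j$ their empirical measure.

### 1.2 Previous results

The best general result on local statistics is due to Figalli and Guionnet [FG]. They treat uniformly convex one-matrix potentials plus a *sufficiently small* interaction. They prove universality of bulk gaps, energy-averaged bulk universality, and Tracy–Widom fluctuations. They also record the belief, coming from physics, that universality should hold at least until a phase transition occurs.

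At large coupling, universality was known in integrable cases. For the Hermitian two-matrix model $\operatorname{Tr}(V_1(X_1)+V_2(X_2)-\tau X_1X_2)$, it was proved by Riemann–Hilbert analysis when $V_1$ is even and $V_2$ is an even quartic, under regularity assumptions [DK, Mo, DKM].

Recent work addresses neighbouring questions. Jekel, Nikitopoulos and Parraud [JNP] obtain large-$N$ expansions for convex models. Guionnet, Huang and Wang [GHW], using [BH], prove bulk universality for noncomposite polynomials in *independent* Wigner matrices. To my knowledge, universality for general interacting matrices beyond small coupling was open, even for convex potentials.

### 1.3 New results

Let $\mathrm{Sine}_\beta(\rho)$ be the bulk limit process of the GOE or GUE with intensity $\rho$, and let $p_k^\rho$ be its correlation functions.

**Theorem 1 (bulk).** *The following hold for every model of type (C), (F) or (U).*

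*(a) Every subsequential limit in law of $\mu_j$ almost surely has a density on $J$. This density is locally $\frac13$-Hölder, and real analytic where it is positive.*

*(b) Suppose $\mu_j$ converges weakly in probability to a deterministic measure, with density $\rho$ on $J$. At every $E\in J$ with $\rho(E)>0$,*
$$\sum_i\delta_{N(\lambda_i^j-E)}\longrightarrow\mathrm{Sine}_\beta(\rho(E))\quad\text{in law}.$$
*If every weak neighbourhood of the limit contains $\mu_j$ w.o.p., then all correlation functions also converge vaguely.*

*(c) Make no convergence assumption. Fix $E_j\in J$ and $O_j\in C_c((0,\infty)\times\mathbb R^{k_j})$, and let $\ell=N^{-1/30}$. Put*
$$\hat\rho_j=\frac{\mu_j([E_j-\ell,E_j+\ell])}{2\ell},\qquad T_j(\rho)=\int O_j(\rho;y)\,p^\rho_{k_j}(y)\,dy,$$
$$S_j=\sum_{i_1,\dots,i_{k_j}\ \rm distinct}O_j\big(\hat\rho_j;\,N(\lambda^j_{i_1}-E_j),\dots,N(\lambda^j_{i_{k_j}}-E_j)\big),$$
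*where $O_j$ and $T_j$ vanish at $\rho=0$. Then, for every $I\subset\{1,\dots,d\}$,*
$$\mathbb E\prod_{j\in I}S_j-\mathbb E\prod_{j\in I}T_j(\hat\rho_j)\longrightarrow0.$$

Part (c) says that, given positive local densities, the local spectra are asymptotically independent sine processes. The densities can remain random. For example, if $\Phi=\frac12\operatorname{Tr}X^2+N((\operatorname{tr}X)^2-1)^2$, the limit is a semicircle centred at $\pm\sqrt3/2$ with a random sign.

With Proposition 3.2, Theorem 1 covers the two-matrix model for both values of $\beta$, every $\tau$, and all $V_1,V_2$ of positive even degree with positive leading coefficients, not both quadratic. It also covers $U(N)$ lattice gauge theory on a finite lattice at every 't Hooft coupling. There the holonomy of any loop that uses some edge exactly once can be taken as a coordinate $X_j$.

**Theorem 2 (edge).** *Consider a model (C) or (F) without external matrices. Suppose there are constants $\alpha>0$ and $R_0<R_1$, with $R_1\le R$ in case (C), such that $\|X\|\le R_0$ w.o.p. and*
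$$D^2\Phi(x)[y,y]\ge\alpha|y|^2\qquad\text{whenever }\|x\|<R_1 .$$
*Then there are deterministic $e_{N,j}$ and $\gamma_{N,j}\asymp1$ such that, for each $k$, the $d$ vectors*
$$\big(\gamma_{N,j}N^{2/3}(\lambda_i^j-e_{N,j})\big)_{i\le k}$$
*converge jointly in law to independent copies of the top $k$ points of the $\mathrm{Airy}_\beta$ process. The hypotheses hold for every uniformly convex potential on the full space without external matrices.*

The lower edge follows by replacing $X$ with $-X$. We make no claim about edges of nonconvex models, where the Tracy–Widom law can fail already for $d=1$. Also, [FG] allows non-analytic one-matrix terms, and external matrices at the edge, which we do not.

Both theorems rest on the next one, in which $\Phi$ need not be a potential. Norms of multilinear maps are always those induced by $\|\cdot\|$. For an open set $\Omega\subset\mathcal H^d$, let $\Omega_a$ be the set of points whose closed $\|\cdot\|$-ball of radius $a$ lies in $\Omega$.

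**Theorem 3 (Gaussian component).** *Given $d,K,r$, there are $t_0,c,C,N_0>0$ such that the following holds for $N\ge N_0$. Suppose the law of a random $X\in\mathcal H^d$, restricted to an open set $\Omega$, has density $e^{-\Phi/\varepsilon}$, where $\Phi$ is smooth and*
$$\|D^m\nabla\Phi(x)\|\le K\,m!\,r^{-m}\qquad(x\in\Omega,\ m\ge0).\tag{1}$$
*Suppose $\delta=\mathbb P(X\notin\Omega_r)<1$. For each $0<t\le t_0$ there is a random $A$, independent of $W$, with*
$$d_{\rm TV}\big(X,\ A+\sqrt t\,W\big)\le\delta+Ce^{-cN}.$$
*The density of $A$ is proportional to $e^{-\Phi_t/\varepsilon}\mathbf 1_{\Omega_{r/2}}$, where $\|D\nabla\Phi_t-D\nabla\Phi\|\le Ct$. If $\Omega$ and $\Phi$ are invariant under simultaneous conjugation, so is $\Phi_t$.*

### 1.4 Method

The strategy comes from Guionnet and Huang [GH]. They realize a matrix integral as a time marginal of matrix Brownian motion. They then tilt the dynamics by an exponential martingale, stopped on leaving the region where the tilt is regular, and show that the tilted process stays in that region. Their optimal tilt is governed by a Burgers equation.

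In [GH] this comparison is accurate to a factor $e^{o(N^2)}$. We make it accurate to $1+O(e^{-cN})$ by solving the finite-$N$ Burgers equation *backwards* in time, up to an exponentially small error. The main estimate, Lemma 2.1, shows that this is possible for a time independent of $N$.

Approximate reversal of the heat flow was introduced for Wigner matrices in [EPRSY], entry by entry and for times tending to zero. Majorants for Hamilton–Jacobi equations appear in [BK]. The local statistics of deformed Gaussian matrices are taken from [LSY] and [AEKS].

## 2. Proof of Theorem 3

Let $W(s)$ be Brownian motion in $\mathcal H^d$ with $W(1)\sim W$. Its generator is $L=\frac\varepsilon2\Delta$. The standard bound on $\mathbb E\|W\|$, Gaussian concentration and Lévy's maximal inequality give constants $w_0,c$, depending only on $d$, with
$$\big(\mathbb E\|W\|^{2N+1}\big)^{\frac1{2N+1}}\le w_0,\qquad \mathbb P\Big(\sup_{s\le t}\|W(s)\|>w\sqrt t\Big)\le e^{-cNw^2}\quad(w\ge w_0).\tag2$$

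The function $e^{-\Psi/\varepsilon}$ solves the heat equation exactly when $\partial_t\Psi=L\Psi-\frac12|\nabla\Psi|^2$. The formal solution starting from $\Phi$ is $\sum_kt^k\Psi_k$, where
$$\Psi_0=\Phi,\qquad (k+1)\Psi_{k+1}=L\Psi_k-\frac12\sum_{i+j=k}\langle u_i,u_j\rangle,\qquad u_k=\nabla\Psi_k.\tag3$$
Each $\Psi_k$ is a smooth function on $\Omega$.

**Lemma 2.1.** *There are $t_1,C_1>0$, depending only on $d,K,r$, such that*
$$\|u_k\|+\|Du_k\|\le C_1t_1^{-k}\quad\text{on }\Omega,\qquad 0\le k\le N.$$

*Proof.* Fix $x_0\in\Omega$. Regard $U(t,x)=\sum_kt^ku_k(x_0+x)$ as a formal power series in $(t,x)$, by Taylor expansion at $x=0$. By (3),
$$\partial_tU=LU-DU[U].$$
Give $x$ weight one and $t$ weight two, and let $U_n$ be the part of $U$ of weight $n$. It is a polynomial, so Duhamel's formula holds for all $t\ge0$ and all $x$:
$$U_n(t,x)=\mathbb E\,U_n(0,x+W(t))-\sum_{i+j=n-1}\int_0^t\mathbb E\,\big(DU_i[U_j]\big)\big(s,x+W(t-s)\big)\,ds.\tag4$$

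We compare $U$ with the solution of the scalar *inviscid* equation $\partial_tM=M\partial_yM$ with $M(0,y)=K/(1-y/r)$. This solution is
$$M(t,y)=\frac{2Kr}{r-y+\sqrt{(r-y)^2-4Krt}}.$$
Its parts of weight $n$, with $y$ of weight one, satisfy
$$M_n(t,y)=K(y/r)^n+\sum_{i+j=n-1}\int_0^t(M_j\,\partial_yM_i)(s,y)\,ds.\tag5$$
In particular they have nonnegative coefficients.

The Laplacian is absorbed by smoothing the norm. Put $p=2N+1$ and
$$n_t(x)=\big(\mathbb E\|x+W(t)\|^p\big)^{1/p}.$$
Independence of increments gives $\mathbb E\,n_s(x+W(t-s))^p=n_t(x)^p$ for $0\le s\le t$. By Jensen's inequality, every polynomial $P$ of degree at most $p$ with nonnegative coefficients therefore satisfies
$$\mathbb E\,P\big(n_s(x+W(t-s))\big)\le P(n_t(x)).\tag6$$

We claim that, for all $n\le p$, $m\ge0$, $t\ge0$ and $x$,
$$\|D^mU_n(t,x)\|\le(\partial_y^mM_n)(t,n_t(x)).\tag7$$
At $t=0$ this follows from (1), since $U_n(0,x)=D^n\nabla\Phi(x_0)[x,\dots,x]/n!$ and $n_0(x)=\|x\|$. For general $t$ we use induction on $n$. If $i+j=n-1$, the Leibniz rule and the induction hypothesis give, at a point $(s,x)$,
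$$\|D^m(DU_i[U_j])\|\le\sum_l\binom ml\|D^{l+1}U_i\|\,\|D^{m-l}U_j\|\le\partial_y^m(M_j\partial_yM_i)(s,n_s(x)).$$
Differentiate (4) $m$ times and apply (6) to each term. By (5), the resulting bound is exactly (7).

Choose $t_1\le r/(32K)$ with $w_0\sqrt{t_1}\le r/2$. Then $M$ is holomorphic near the closed bidisc $|t|\le t_1$, $|y|\le r/2$, and $n_{t_1}(0)\le r/2$ by (2). Since $U_{2k}(t,0)=t^ku_k(x_0)$ and $DU_{2k+1}(t,0)=t^kDu_k(x_0)$, estimate (7) gives, for $k\le N$,
$$t_1^k\|u_k(x_0)\|\le M(t_1,r/2),\qquad t_1^k\|Du_k(x_0)\|\le\partial_yM(t_1,r/2).\qquad\square$$

**The approximate backward solution.** For $0\le s\le t_1/2$ define
$$\Phi_s=\sum_{k=0}^N(-s)^k\Psi_k.$$
Lemma 2.1 gives $\|\nabla\Phi_s\|\le2C_1$ and $\|D\nabla\Phi_s-D\nabla\Phi\|\le Cs$. The recursion (3) preserves conjugation invariance. It also gives
$$\mathcal R_s:=\partial_s\Phi_s+L\Phi_s-\tfrac12|\nabla\Phi_s|^2=(-s)^NL\Psi_N-\frac12\sum_{\substack{i,j\le N\\ i+j\ge N}}(-s)^{i+j}\langle u_i,u_j\rangle.$$
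We have $|\langle x,y\rangle|\le dN\|x\|\|y\|$ and $L\Psi_N=\frac12\mathbb E\langle W,Du_N[W]\rangle$. Hence
$$|\mathcal R_s|\le CN^32^{-N}\quad\text{on }\Omega.\tag8$$

**The change of measure.** Choose $t_0\le\min(1,t_1/2)$ with $2C_1t_0+w_0\sqrt{t_0}\le r/2$, and fix $t\le t_0$. Put
$$f=e^{-\Phi/\varepsilon},\qquad g=e^{-\Phi_t/\varepsilon}\mathbf 1_{\Omega_{r/2}}.$$
For $y\in\Omega$, let $\tau_y$ be the exit time of $y+W(\cdot)$ from $\Omega$, and set
$$q(y)=\mathbb E\big[g(y+W(t))\,\mathbf 1_{\tau_y>t}\big].$$

The process $b_s=-\nabla\Phi_s(y+W(s))\mathbf 1_{s<\tau_y}$ is bounded. Therefore
$$\mathcal Z=\exp\Big(\frac1\varepsilon\int_0^t\langle b_s,dW(s)\rangle-\frac1{2\varepsilon}\int_0^t|b_s|^2ds\Big)$$
defines a probability measure $\widetilde{\mathbb P}=\mathcal Z\,\mathbb P$. On $\{\tau_y>t\}$, Itô's formula for $\Phi_s(y+W(s))$ reads
$$e^{-\Phi_t(y+W(t))/\varepsilon}=f(y)\,\mathcal Z\,\exp\Big(-\frac1\varepsilon\int_0^t\mathcal R_s(y+W(s))\,ds\Big).$$
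By (8),
$$q(y)=\big(1+O(e^{-N/2})\big)\,f(y)\,\widetilde{\mathbb P}\big(\tau_y>t,\ y+W(t)\in\Omega_{r/2}\big).$$

By Girsanov's theorem, under $\widetilde{\mathbb P}$ the process $W$ is a Brownian motion plus a drift of norm at most $2C_1$. So $\sup_{s\le t}\|W(s)\|\le r/2$ with $\widetilde{\mathbb P}$-probability at least $1-e^{-cN}$. For $y\in\Omega_r$ this implies the event in the last display. Thus, with $\theta=Ce^{-cN}$,
$$q\le(1+\theta)f\ \text{ on }\Omega,\qquad q\ge(1-\theta)f\ \text{ on }\Omega_r.\tag9$$

The heat kernel killed outside $\Omega$ is symmetric. Hence, for Borel $B\subset\Omega$,
$$\int_Bq=\int g(x)\,\mathbb P\big(\tau_x>t,\ x+W(t)\in B\big)\,dx.\tag{10}$$
For $x\in\Omega_{r/2}$, (2) gives $\mathbb P(\tau_x>t)\ge1-\theta$. Taking $B=\Omega$ and using (9), we find
$$0<\int g\le\frac{1+\theta}{1-\theta}.$$
Let $A$ have density $g/\int g$. By (10) and (9), the density of $A+W(t)$ on $\Omega_r$ is at least $q/\int g\ge(1-3\theta)f$. The total variation distance from $X$ is therefore at most $\delta+3\theta$. $\square$

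## 3. Application to the models

**Proposition 3.1.** *Define $H\in\mathcal H^d$ and maps $\varphi_j:\mathbb R\to J$ as follows.*

* *In case (F), $X_j=H_j$ and $\varphi_j(h)=h$.*
* *In case (C), $X_j=R\tanh H_j$ and $\varphi_j(h)=R\tanh h$.*
* *In case (U), $X_j=e^{i\theta_j}(1+iH_j)(1-iH_j)^{-1}$ and $\varphi_j(h)=\theta_j+2\arctan h$, for any fixed angles $\theta_j$.*

*There are a constant $t\in(0,1]$ and a coupling in which $H=A+\sqrt t\,W$ w.o.p., with $A$ independent of $W$. For each $D$ there is $C_D$ with $\mathbb P(\|A\|>N^{C_D})=O(N^{-D})$.*

*Proof.* Let $\Pi$ take the Hermitian part ($\beta=2$) or the real symmetric part ($\beta=1$) of a complex matrix. It is a real-linear contraction in operator norm. Suppose a gradient has the form $\Pi G$, where $G$ is holomorphic and bounded by $K$ on the $\frac12$-neighbourhood of $\Omega$ in $M_N(\mathbb C)^d$. Cauchy's formula on polydiscs gives $\|D^mG\|\le K(2m)^m$ on $\Omega$. So (1) holds for every $r\le1/(2e)$. We verify this criterion in each case.

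*Case (F).* Take $\Omega=\{\|x\|<R_0+1\}$. By cyclicity of the trace, the derivative of $NQ(\operatorname{tr}w_1,\dots)$ at $Z$ in direction $Y$ is $\sum_j\operatorname{Tr}(G_j(Z)Y_j)$. Each $G_j$ is a fixed linear combination of words multiplied by normalized traces of words, so it is holomorphic and bounded on bounded sets. Moreover $\nabla\Phi=\Pi G$.

In the other two cases we take $\Omega=\mathcal H^d$. The preceding argument still works if each letter is replaced by a bounded holomorphic function $f(Z_j)$ satisfying
$$Df(Z)[Y]=\sum_nP_n(Z)\,Y\,Q_n(Z),\qquad\sum_n\|P_n(Z)\|\,\|Q_n(Z)\|\le C.\tag{11}$$
Indeed, a term $G$ of the gradient then becomes $\sum_nQ_nGP_n$. It remains to check (11) and to treat the Jacobians.

*Case (C).* With $a_n=i\pi(n+\frac12)$, the partial fraction expansion gives
$$D\tanh(Z)[Y]=-\sum_{n\in\mathbb Z}(Z-a_n)^{-1}Y(Z-a_n)^{-1}.$$
Within distance $\frac12$ of a Hermitian matrix, $\|(Z-a_n)^{-1}\|\le(|a_n|-\frac12)^{-1}$. This proves (11). Integrating from that Hermitian matrix also bounds $\tanh Z$.

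If $H\in\mathcal H$ has eigenvalues $h_i$, the Jacobian of $H\mapsto\tanh H$ is
$$\prod_{i<k}\Big(\frac{\sinh(h_i-h_k)}{h_i-h_k}\Big)^\beta\prod_i(\cosh h_i)^{-\beta(N-1)-2}.$$
The gradient of $-\varepsilon$ times its logarithm is
$$-2(\mathrm{id}\otimes\operatorname{tr})\,\psi(H\otimes1-1\otimes H)+\varepsilon\big(\beta(N-1)+2\big)\tanh H,\qquad\psi(x)=\coth x-\frac1x.$$
The function $\psi$ is bounded on $\mathbb R$ and has the analogous partial fraction expansion, with poles $i\pi n$, $n\ne0$. So it is bounded on matrices within distance $1$ of a Hermitian matrix. The normalized partial trace is a contraction, and the criterion holds.

*Case (U).* The matrices $X_j^{\pm1}$ are affine functions of the resolvents $(1\mp iH_j)^{-1}$, which gives boundedness and (11). Haar measure becomes a multiple of $\det(1+H^2)^{-N}dH$. This adds $(H+i)^{-1}+(H-i)^{-1}$ to the gradient, so the criterion holds.

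Theorem 3 now gives the coupling. By (2), it suffices to prove the tail bound for $H$ in place of $A$. It is immediate in case (F).

In case (C), the density of $X$ relative to the uniform law on the ball is at most $e^{CN^2}$. The shell $\{\|x\|>R\tanh N^3\}$ has relative volume at most $2dN^2e^{-2N^3}$. So $\|H\|\le N^3$ w.o.p.

In case (U), replacing $X_j$ by $e^{ia}X_j$ with $|a|\le N^{-2}$ changes the density by a bounded factor. Averaging over such $a$ shows that an arc $I$ contains on average at most $CN^3|I|$ eigenangles. Apply this to an arc of length $O(N^{-D-3})$ around $\theta_j+\pi$. $\square$

The next criterion makes case (F) unconditional for the usual models. See [GM] for related confinement results. The proof adapts the extremal-particle argument of [GH, Proposition 3.5].

**Proposition 3.2.** *Let $\Phi=\sum_jc_j\operatorname{Tr}X_j^{2p_j}+\Phi'$ with $c_j>0$ and integers $p_j\ge1$. Give $X_j$ weight $1/(2p_j)$ and external matrices weight zero. If every monomial of the potential $\Phi'$ has total weight less than one, the model is confined.*

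*Proof.* Hölder's and Young's inequalities show that $e^{-\Phi/\varepsilon}$ is integrable. Consider the diffusion $dX=dW-\frac12\nabla\Phi(X)\,ds$ on $[0,1]$. Put
$$Z(s)=X(s)-W(s),\qquad [x]=\max_j\|x_j\|^{2p_j},\qquad h(s)=[Z(s)],\qquad w=1+\sup_{s\le1}\|W(s)\|.$$
Expanding $\nabla\Phi(Z+W)$, we find $\vartheta<1$ such that, whenever $h\ge1$,
$$Z_j'=-p_jc_jZ_j^{2p_j-1}+F_j,\qquad\|F_j\|\le Cw^Ch^{\vartheta-1/(2p_j)}.$$

The function $h$ is locally Lipschitz. At a point $s$ of differentiability, choose $j$ and a unit eigenvector $v$ of $Z_j(s)$ whose eigenvalue $\lambda$ satisfies $\lambda^{2p_j}=h(s)$. The function $(v^*Z_j(\cdot)v)^{2p_j}$ touches $h$ from below at $s$. Hence
$$h'(s)=2p_j\lambda^{2p_j-1}\,v^*Z_j'(s)v\le-c|\lambda|^{4p_j-2}\le-ch(s)$$
as soon as $h(s)\ge C'w^{C'}$. In particular the diffusion does not explode, so it preserves the Gibbs measure. We also get $h(1)\le\max(e^{-c}h(0),C'w^{C'})$, and therefore, with a new $C$,
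$$[X(1)]\le\max\big(e^{-c/4}[X(0)],\,Cw^C\big).$$
In equilibrium this gives
$$\mathbb P([X]>y)\le\mathbb P([X]>e^{c/4}y)+\mathbb P(Cw^C>y).$$
Iterating and using (2), we obtain $\mathbb P([X]>y)\le Ce^{-cN}$ for a large constant $y$. $\square$

## 4. Deformed Gaussian matrices

This section collects what we need about $a+\sqrt t\,W$, where $a\in\mathcal H$ is deterministic and $W$ is a single GOE or GUE matrix. The arguments are standard. We include them because we have no regularity information about $a$.

Write $m_\nu(z)=\int(x-z)^{-1}d\nu(x)$, and $m_Y$ for this transform of the spectral measure $\mu_Y$ of a matrix $Y$. Let $\sigma_\tau$ be the semicircle law of variance $\tau$. The transform $m_\tau(z)$ of $\nu\boxplus\sigma_\tau$ is, for $z\in\mathbb C_+$, the unique solution in $\mathbb C_+$ of
$$m=m_\nu(z+\tau m).\tag{12}$$

**Lemma 4.1** (essentially Biane [Bi]). *We have $|m_\tau|\le\tau^{-1/2}$, and $(\operatorname{Im}m_\tau)^3$ is $\frac3{2\tau^2}$-Lipschitz on $\mathbb C_+$. Let $\mathcal K_\tau$ be the vague closure of the set of all $\nu\boxplus\sigma_\tau$. Every measure in $\mathcal K_\tau$ has a $\frac13$-Hölder density that is analytic where positive. On $\mathcal K_\tau$, vague convergence implies locally uniform convergence of densities.*

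*Proof.* Put $\omega=z+\tau m_\tau(z)$, $v=\operatorname{Im}m_\tau(z)$ and $I_k=\int|x-\omega|^{-k}d\nu(x)$. Then $v=I_2\operatorname{Im}\omega$ and $\operatorname{Im}\omega>\tau v$, so
$$\tau I_2<1.\tag{13}$$
Thus $|m_\tau|^2$ and $|m_\nu'(\omega)|$ are at most $1/\tau$. Since $I_4\ge I_2^2$,
$$\operatorname{Re}\big(1-\tau m_\nu'(\omega)\big)=1-\tau I_2+2\tau(\operatorname{Im}\omega)^2I_4\ge2\tau v^2.\tag{14}$$
From $m_\tau'=m_\nu'(\omega)/(1-\tau m_\nu'(\omega))$ we get $|m_\tau'|\le1/(2\tau^2v^2)$. This is the Lipschitz bound. The densities $v/\pi$ are therefore uniformly bounded and uniformly $\frac13$-Hölder.

Relations (12) and (14) pass to vague limits, with $\nu$ a subprobability measure. At a real point where $v>0$, we have $\omega\in\mathbb C_+$ and $1-\tau m_\nu'(\omega)\ne0$. The inverse function theorem for $\omega\mapsto\omega-\tau m_\nu(\omega)$ gives analyticity there. $\square$

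**Lemma 4.2.** *Let $Y=a+\sqrt\tau\,W$ with $0<\tau\le1$, let $\nu=\mu_a$, and let $x\in\mathbb R$. Uniformly in $a,\tau,x$, w.o.p.,*
$$|m_Y(z)-m_\tau(z)|\le N^{-1/2}\qquad\text{for all }z\text{ with }|\operatorname{Re}z-x|\le1,\quad N^{-1/20}\le\operatorname{Im}z\le10.$$

*Proof.* We use the argument of [HT]. Put $\eta=\operatorname{Im}z$, $G=(Y-z)^{-1}$, $g=\operatorname{tr}G$ and $\omega=z+\tau\mathbb Eg$. As a function of the underlying standard Gaussian variables, $g$ is $C/(N\eta^2)$-Lipschitz. Gaussian integration by parts gives
$$(a-\omega)\mathbb EG=1+\tau\,\mathbb E[(g-\mathbb Eg)G]+\tau\Big(\frac2\beta-1\Big)\frac{\mathbb EG^2}N.$$
Multiply by $(a-\omega)^{-1}$ and take the trace. We get $\mathbb Eg=m_\nu(\omega)+\xi$ with $|\xi|\le C/(N\eta^4)$.

The point $z'=z+\tau\xi$ has imaginary part at least $\eta/2$, and $\omega=z'+\tau m_\nu(\omega)$. Uniqueness in (12) gives $m_\nu(\omega)=m_\tau(z')$. Hence
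$$|\mathbb Eg-m_\tau(z)|\le C/(N\eta^6)\le CN^{-7/10}.$$
By Gaussian concentration, $\mathbb P(|g-\mathbb Eg|>N^{-7/10})\le Ce^{-cN^{2/5}}$. A union bound over a grid of mesh $N^{-1}$ completes the proof. $\square$

We use the following special case of [LSY, Theorem 2.2]. As noted there, it holds in both symmetry classes.

**Theorem (Landon–Sosoe–Yau).** *Let $s=N^{-1/25}$. Let $V\in\mathcal H$ be deterministic, with $\|V\|\le N^C$ and*
$$c\le\operatorname{Im}m_V(y+i\eta)\le C\qquad\text{for }|y-x|\le N^{-1/100},\quad N^{-1/20}\le\eta\le10.\tag{15}$$
*Let $\rho_*$ be the density of $\mu_V\boxplus\sigma_s$ at $x$. Then the correlation functions of the points $N\rho_*(\lambda_i(V+\sqrt s\,W)-x)$ converge vaguely to those of $\mathrm{Sine}_\beta(1)$.*

Fix $t\in(0,1]$, and let $\rho_a$ denote the density of $\mu_a\boxplus\sigma_t$.

**Proposition 4.3.** *Let $a=a_N$ satisfy $\|a\|\le N^C$ and $\rho_a(x)\to\rho\ge0$. Put $Y=a+\sqrt t\,W$.*

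*(i) If $I_N\ni x$ are intervals of length $\asymp\ell$, then $\mu_Y(I_N)/|I_N|=\rho+o(1)$ w.o.p., with a deterministic error bound.*

*(ii) If $\rho>0$, the correlation functions of the points $N(\lambda_i(Y)-x)$ converge vaguely to those of $\mathrm{Sine}_\beta(\rho)$.*

*Proof.* (i) On the event of Lemma 4.2, Lemma 4.1 gives $\operatorname{Im}m_Y(x+\ell w)\to\pi\rho$ for every $w\in\mathbb C_+$. Up to the factor $\pi$, these are the Poisson integrals of the measures $\ell^{-1}\mu_Y(x+\ell\,\cdot)$. Those measures therefore converge vaguely to $\rho$ times Lebesgue measure, which gives (i).

(ii) Write $Y=V+\sqrt s\,W$ in law, where $V=a+\sqrt{t-s}\,W'$ and $W'$ is an independent copy of $W$. We have $m_t(z)=m_{t-s}(z+sm_t(z))$, so Lemma 4.1 gives
$$\big|\operatorname{Im}m_{t-s}(z)-\pi\rho_a(x)\big|\le C(|z-x|+s)^{1/3}.$$
By Lemma 4.2, w.o.p., throughout the domain of that lemma,
$$\big|\operatorname{Im}m_V(z)-\pi\rho\big|\le C|z-x|^{1/3}+o(1).\tag{16}$$
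Also $\|V\|\le N^C+w_0$ w.o.p. Fix any sequence of matrices $V$ with these two properties.

The upper bound in (15) follows from (16). So does the lower bound when $\eta$ is below a small constant. For larger $\eta$, use that $\eta\operatorname{Im}m_V(y+i\eta)$ increases with $\eta$.

It remains to identify $\rho_*$. Let $\tilde m$ be the transform of $\mu_V\boxplus\sigma_s$. For $0<\eta\le\sqrt s$, put $\omega=x+i\eta+s\tilde m(x+i\eta)$. Then $|\omega-x|\le2\sqrt s$, and $s\int|y-\omega|^{-2}d\mu_V(y)<1$ by (13). If $\operatorname{Im}\omega<N^{-1/20}$, then (15) makes this last quantity at least $csN^{1/20}$, which tends to infinity. Hence $\operatorname{Im}\omega\ge N^{-1/20}$, and (16) yields
$$\operatorname{Im}\tilde m(x+i\eta)=\operatorname{Im}m_V(\omega)=\pi\rho+o(1).$$
Letting $\eta\downarrow0$ gives $\rho_*\to\rho$.

The cited theorem now proves (ii) conditionally on $V$. Since the sequence was arbitrary, the convergence is uniform over such $V$. The exceptional event is negligible, because a $k$-point statistic is $O(N^k)$. $\square$

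## 5. Proof of Theorem 1

Use the coupling of Proposition 3.1. All statistics in the theorem are bounded by a power of $N$, so we may assume $H=A+\sqrt t\,W$. The eigenvalues of $X_j$ are the images under $\varphi_j$ of those of $H_j$.

**(a)** On subprobability measures, the vague topology is metrized by the supremum of $|m_\mu-m_{\mu'}|$ over the box $|\operatorname{Re}z|\le1\le\operatorname{Im}z\le2$. By Lemma 4.2, in this metric,
$$\operatorname{dist}\big(\mu_{H_j},\ \mu_{A_j}\boxplus\sigma_t\big)\le N^{-1/2}\quad\text{w.o.p.}\tag{17}$$
So every limit in law of $\mu_{H_j}$ lies almost surely in $\mathcal K_t$. Apply Lemma 4.1 and the analytic change of variable $\varphi_j$. In case (U), two choices of $\theta_j$ cover the circle.

**(c)** In case (U) choose $\theta_j=E_j$. Put $x_j=\varphi_j^{-1}(E_j)$ and $\varrho_j(a)=\rho_a(x_j)/\varphi_j'(x_j)$. Let $\mathbb E_a$ denote expectation when $H_j=a+\sqrt t\,W_j$. We claim that, for every $C$,
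$$\sup_{\|a\|\le N^C}\Big(\big|\mathbb E_aS_j-T_j(\varrho_j(a))\big|+\big|\mathbb E_aT_j(\hat\rho_j)-T_j(\varrho_j(a))\big|\Big)\to0.\tag{18}$$

Since $\varrho_j$ is bounded, it suffices to consider sequences with $\varrho_j(a_N)\to\rho\ge0$. Proposition 4.3(i) gives $\hat\rho_j=\rho+o(1)$ w.o.p. This settles the second term, because $T_j$ is bounded and continuous. If $\rho=0$, then $S_j=0$ w.o.p., which settles the first term too.

Suppose $\rho>0$. On windows of width $O(1/N)$ around $x_j$,
$$N(\varphi_j(h)-E_j)=\varphi_j'(x_j)\,N(h-x_j)+O(1/N).$$
So, by Proposition 4.3(ii), the correlation functions of the points $N(\lambda_i^j-E_j)$ converge to those of $\mathrm{Sine}_\beta(\rho)$. In addition, w.o.p.,
$$|O_j(\hat\rho_j;y)-O_j(\rho;y)|\le o(1)\chi(y)$$
for a fixed $\chi\in C_c(\mathbb R^{k_j})$. Thus $\mathbb E_aS_j\to T_j(\rho)$, which proves (18).

Given $A$, the matrices $H_j$ are independent. By (18), on the event $\|A\|\le N^{C_D}$, the conditional expectations of both products in (c) equal $\prod_{j\in I}T_j(\varrho_j(A_j))+o(1)$. Choosing $D>\sum_jk_j$ makes the complementary event negligible.

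**(b)** Take $E_j=E$. By (17) and the last assertion of Lemma 4.1, $\varrho_j(A_j)\to\rho(E)$ in probability. Along every deterministic sequence with $\|a_N\|\le N^C$ and $\varrho_j(a_N)\to\rho(E)$, we have just shown that the conditional correlation functions converge to those of $\mathrm{Sine}_\beta(\rho(E))$. The sine process is determined by its correlation functions, so the conditional laws converge as well. Averaging over $A$ gives convergence in law.

Under the stronger hypothesis, $|\varrho_j(A_j)-\rho(E)|\le\eta$ holds w.o.p. for each fixed $\eta>0$. We may then also average the $k$-point statistics, which are $O(N^k)$. $\square$

## 6. Proof of Theorem 2

Apply Theorem 3 to $X$ itself, with $\Omega=\{\|x\|<R_1\}$ and $r<\min(R_1-R_0,1/(2e))$. We may then assume $X=A+\sqrt t\,W$ with $\|A\|\le R_1$.

The operator $D\nabla\Phi_t-D\nabla\Phi$ is self-adjoint for $\langle\cdot,\cdot\rangle$. Its eigenvalues are bounded by any of its induced norms, hence by $Ct$. Fix $t$ so small that $D^2\Phi_t\ge\alpha/2$.

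Given $A$, the $X_j$ are independent. It therefore suffices to prove convergence in probability of the conditional law for each $j$. Write $a=A_j$, with eigenvalues $a_1\ge\dots\ge a_N$.

**Step 1: comparison of gaps.** By Prékopa's theorem, the density of $a$ is $e^{-\alpha|a|^2/4\varepsilon}$ times a log-concave function. By Caffarelli's contraction theorem [Ca], the Brenier map $\mathcal T$ from the GOE or GUE law to the law of $a$ is $\Lambda$-Lipschitz for $|\cdot|$, with $\Lambda=\sqrt{2/\alpha}$. This map is monotone. By uniqueness, it commutes with conjugations.

Let $D$ be diagonal with entries $g_1>\dots>g_N$. Then $\mathcal T(D)$ commutes with all diagonal sign matrices, so it is diagonal. Let $D'$ be obtained from $D$ by exchanging the entries $i<k$. Monotonicity and the Lipschitz bound for the pair $D,D'$ give
$$0\le\mathcal T(D)_{ii}-\mathcal T(D)_{kk}\le\Lambda(g_i-g_k).$$
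We can therefore couple $a$ with GOE or GUE eigenvalues $g_i$ so that
$$a_1-a_i\le\Lambda(g_1-g_i)\qquad\text{for all }i.\tag{19}$$

Let $\nu_a$ be the classical convolution of $\mu_a$ with $\sigma_{(2/\beta-1)t/N}$, so that $\nu_a=\mu_a$ when $\beta=2$. Put $b_a=\max\operatorname{supp}\nu_a=a_1+O(N^{-1/2})$. The integral
$$\int\big(\kappa+\Lambda(2-y)\big)^{-2}d\sigma_1(y)$$
diverges as $\kappa\downarrow0$. By (19), the semicircle law and $g_1\to2$, there is a constant $\kappa>0$ such that, with probability tending to one,
$$t\int(b_a+\kappa-y)^{-2}d\nu_a(y)>1.\tag{20}$$

**Step 2: the conditional limit.** Fix $a$ satisfying (20), and take it diagonal. We apply the edge universality theorem of [AEKS, Section 2]. For $a+\sqrt t\,W_j$, its matrix Dyson equation is
$$-M^{-1}=z-a+t\operatorname{tr}M+(2/\beta-1)\,tM^{\mathsf T}/N.$$
The solution is diagonal. Its $i$th entry is the Stieltjes transform, at $\omega(z)=z+t\operatorname{tr}M(z)$, of $\sigma_{(2/\beta-1)t/N}$ shifted by $a_i$. Hence the associated density of states is $\nu_a\boxplus\sigma_t$, and
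$$\|M(z)\|\le1/\operatorname{dist}(\omega(z),\operatorname{supp}\nu_a).$$

For bounded $a$ and fixed $t$, the theorem says the following. Let $e$ be the right endpoint of the support of this density, and suppose that:

* the density is asymptotic to $\pi^{-1}\gamma^{3/2}\sqrt{e-y}$ as $y\uparrow e$, with $\gamma\asymp1$;
* $\|M(z)\|\le C$ for $|\operatorname{Re}z-e|\le c$ and $0<\operatorname{Im}z\le1$.

Then $(\gamma N^{2/3}(\lambda_i-e))_{i\le k}$ converges to the top $k$ points of $\mathrm{Airy}_\beta$, uniformly for given constants.

To verify these conditions, put $F_a(\omega)=\omega-tm_{\nu_a}(\omega)$. It is strictly convex on $(b_a,\infty)$. By (20), it has a critical point $\omega_a\in(b_a+\kappa,\,b_a+\sqrt t]$. Set
$$e_a=F_a(\omega_a),\qquad\gamma_a=\Big(\frac2{t^2F_a''(\omega_a)}\Big)^{1/3}.$$
On the disc $|\omega-\omega_a|\le\kappa/2$, the function $F_a$ is holomorphic and uniformly bounded, and $F_a''(\omega_a)\asymp1$. So $F_a=e_a+\zeta^2$ on a disc of fixed radius, where $\zeta$ is conformal, real on the real axis, and $\zeta'(\omega_a)=(F_a''(\omega_a)/2)^{1/2}$.

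For $z\in\mathbb C_+$ within a small fixed distance of $e_a$, the equation $F_a(\omega)=z$ therefore has a solution in $\mathbb C_+$ with $|\omega-\omega_a|\le\kappa/2$. By uniqueness in (12), this solution is $\omega(z)$. This bounds $M$ near $e_a$. Away from the real axis we have $\|M\|\le1/\operatorname{Im}z$.

The density equals $\operatorname{Im}\omega/(\pi t)$, so it has the required asymptotics with $\gamma=\gamma_a$. It vanishes on $(e_a,\infty)$, because $F_a$ maps $(\omega_a,\infty)$ onto that interval with positive derivative. Thus the conditional limit holds with centring $e_a$ and scale $\gamma_a$.

**Step 3: deterministic normalization.** The matrix $a$ is a $\Lambda$-Lipschitz image of a GOE or GUE matrix. By Gaussian concentration, $b_a$ is within $o(1)$ of its median $\bar b$ in probability. So, with probability tending to one,
$$b_a\le\bar b+\kappa/4\qquad\text{and}\qquad\omega_a\in I:=[\bar b+\kappa/2,\ \bar b+2].$$
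On this event, for $\omega\in I$, each of $F_a(\omega),F_a'(\omega),F_a''(\omega)$ equals $\operatorname{tr}f(a)$ for a deterministic function $f$ with bounded Lipschitz constant. Such statistics have sub-Gaussian fluctuations of order $1/N$.

Let $a'$ be an independent copy of $a$. A grid argument gives
$$\|F_a-F_{a'}\|_{C^2(I)}\le N^{-9/10}$$
with probability tending to one. On $I$ we have $F_a''\asymp1$ and $|F_a'''|\le C$. It follows that
$$|e_a-e_{a'}|+|\omega_a-\omega_{a'}|+|\gamma_a-\gamma_{a'}|\le CN^{-9/10}.$$
By Fubini's theorem, we can choose a deterministic $a'$ satisfying (20) for which this still holds with probability tending to one. Take $e_{N,j}=e_{a'}$ and $\gamma_{N,j}=\gamma_{a'}$. Since $N^{2/3-9/10}\to0$, the asserted convergence follows.

**Globally convex potentials.** Finally, suppose $D^2\Phi\ge\alpha$ on all of $\mathcal H^d$. We check confinement. The proof of (19) applies to $X_j$ and gives $\lambda_1^j-\lambda_N^j\le C$ w.o.p. Integration by parts gives
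$$\mathbb E\langle X,\nabla\Phi(X)\rangle=\varepsilon\dim\mathcal H^d\le2dN,$$
while $\langle X,\nabla\Phi(X)\rangle\ge\alpha|X|^2-C\sqrt N|X|$. So $\mathbb E|X|^2\le CN$, and $\mathbb E\operatorname{tr}X_j$ is bounded. By concentration, $\operatorname{tr}X_j$ is bounded w.o.p. Hence so is $\|X_j\|$. $\square$

## References

[AEKS] J. Alt, L. Erdős, T. Krüger, D. Schröder, *Correlated random matrices: band rigidity and edge universality*, Ann. Probab. 48 (2020), 963–1001.

[Bi] P. Biane, *On the free convolution with a semi-circular distribution*, Indiana Univ. Math. J. 46 (1997), 705–718.

[BH] P. Bourgade, J. Huang, *Loop equations characterize random matrix statistics*, arXiv:2607.07617.

[BK] D. Brydges, T. Kennedy, *Mayer expansions and the Hamilton–Jacobi equation*, J. Stat. Phys. 48 (1987).

[Ca] L. Caffarelli, *Monotonicity properties of optimal transportation and the FKG and related inequalities*, Comm. Math. Phys. 214 (2000).

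[DK] M. Duits, A. Kuijlaars, *Universality in the two-matrix model: a Riemann–Hilbert steepest-descent analysis*, Comm. Pure Appl. Math. 62 (2009).

[DKM] M. Duits, A. Kuijlaars, M. Y. Mo, *The Hermitian two matrix model with an even quartic potential*, Mem. Amer. Math. Soc. 217 (2012).

[EPRSY] L. Erdős, S. Péché, J. Ramírez, B. Schlein, H.-T. Yau, *Bulk universality for Wigner matrices*, Comm. Pure Appl. Math. 63 (2010).

[FG] A. Figalli, A. Guionnet, *Universality in several-matrix models via approximate transport maps*, Acta Math. 217 (2016), 81–176.

[GH] A. Guionnet, J. Huang, *Large deviations asymptotics of rectangular spherical integral*, arXiv preprint, June 2021.

[GHW] A. Guionnet, J. Huang, X. Wang, *Bulk universality for polynomials of Wigner matrices*, arXiv:2612.10014.

[GM] A. Guionnet, É. Maurel-Segala, *Matrix models at low temperature*, arXiv preprint, 2022.

[HT] U. Haagerup, S. Thorbjørnsen, *A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group*, Ann. of Math. 162 (2005).

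[JNP] D. Jekel, E. Nikitopoulos, F. Parraud, *Asymptotic expansion for transport maps between laws of multimatrix models*, arXiv:2604.03213.

[LSY] B. Landon, P. Sosoe, H.-T. Yau, *Fixed energy universality of Dyson Brownian motion*, Adv. Math. 346 (2019); arXiv:1609.09011.

[Mo] M. Y. Mo, *Universality in the two matrix model with a monomial quartic and a general even polynomial potential*, arXiv:0811.0620.
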